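\documentclass[10pt]{article}

\usepackage{amssymb,amsmath,amsfonts,amsthm,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Jj}{\mathcal{J}}
\newcommand{\Nc}{N_{\mathrm{c}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\newcommand{\jp}[1]{\langle #1 \rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Odd}{\operatorname{Odd}}
\newcommand{\Si}{\operatorname{Si}}
\newcommand{\Zb}{Z^\flat}

\numberwithin{equation}{section}

\begin{document}

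\title{{\bf A Continuum of Fast Blow-Up Rates \\ for Boson Stars of Negative Energy}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the rate of blow-up for the boson star equation
\[ i \dt u= \sqrt{-\Delta + m^2}\, u - (|x|^{-1} \ast |u|^2) u \quad \mbox{on $\RR^3$}. \]
For every $m \geq 0$ and every $\nu>2$ we construct a spherically symmetric solution of finite, negative energy, with charge arbitrarily close to the critical value, such that $\|u(t)\|_{H^{1/2}} \sim C(T-t)^{-\nu}$. Its blow-up profile is the ground state. Thus the blow-up rates form a continuum, and no power of $T-t$ bounds them all. This is in contrast with the log-log upper bounds known at negative energy for the $L^2$-critical Schr\"odinger and half-wave equations. The collapse is steered by an infinite train of wave packets, which exchange charge with the star through a three-wave resonance.
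\end{abstract}

\section{Introduction}

This paper is about the speed at which solutions of
\begin{equation} \label{eq-bs}
 i \dt u = \sqrt{-\Delta+m^2}\, u - \big( \frac{1}{|x|} \ast |u|^2 \big) u \quad \mbox{on $\RR^3$}
\end{equation}
blow up. Here $m \geq 0$. Equation (\ref{eq-bs}) is the mean-field model of a pseudo-relativistic {\em boson star} \cite{ES,LY}, and its singularities represent gravitational collapse. It conserves the charge and the energy,
\[
\Nn(u)=\int |u|^2, \qquad \En(u)=\frac12 \ip{u}{\sqrt{-\Delta+m^2}\,u}-\frac14 \int \big( \frac{1}{|x|} \ast |u|^2 \big) |u|^2 .
\]

Fr\"ohlich and Lenzmann \cite{FL} proved that spherically symmetric data in $C_c^\infty(\RR^3)$ with $\En(u_0)<0$ blow up at a finite time $T$. They asked for upper bounds on the rate of blow-up and for information on the profile. We show that in the energy space no power of $T-t$ is such an upper bound, even for spherically symmetric solutions of negative energy and almost critical charge. For every $\nu>2$ there is a solution of this kind with
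\begin{equation} \label{eq-rate}
\|u(t)\|_{H^{1/2}} = (C+o(1))\,(T-t)^{-\nu} \quad \mbox{as $t \nearrow T$},
\end{equation}
and we determine its asymptotic form; see Theorem \ref{th-main}.

Let us recall what is known. The Cauchy problem is locally well-posed in $H^s(\RR^3)$ for $s \geq 1/2$, and solutions with $\Nn(u_0)<\Nc$ are global \cite{Le}. The critical charge is $\Nc=\Nn(Q)$, where the {\em ground state} $Q>0$ solves
\begin{equation} \label{eq-Q}
\sqrt{-\Delta}\,Q+Q=\big( \frac{1}{|x|} \ast Q^2 \big) Q .
\end{equation}
Uniqueness and nondegeneracy of $Q$ were recently proved by Chen, Guo, Wei and Yu \cite{CGWY}, and we use their result. Lenzmann and Lewin \cite{LL} showed that a spherically symmetric blow-up solution concentrates a charge of at least $\Nc$ at the origin. We know of no published result that determines the rate of any blow-up solution of (\ref{eq-bs}).

Related equations suggest an answer quite different from (\ref{eq-rate}). For the $L^2$-critical nonlinear Schr\"odinger equation in low dimensions, negative energy and almost critical charge imply the log-log upper bound of Merle and Rapha\"el \cite{MR}. For even solutions of the one-dimensional half-wave equation, which has the same dispersion as (\ref{eq-bs}), the same hypotheses imply finite-time blow-up and
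\begin{equation} \label{eq-loglog}
\|u(t)\|_{\dot H^{1/2}} \leq C \Big( \frac{\log|\log(T-t)|}{T-t} \Big)^{1/2},
\end{equation}
by the work of Park \cite{Pa} and of Kim, Kwon and Park \cite{KKP}. Our theorem shows that the analogue of (\ref{eq-loglog}) is false for boson stars. At positive energy, the rate $(T-t)^{-1}$ occurs for both of these equations \cite{BW,KLR}, and Martel and Rapha\"el \cite{MaR} exceeded it by a logarithm with several Schr\"odinger bubbles. Continua of rates are known for wave maps \cite{KST}, for the critical gKdV equation \cite{MMR}, and for the Chern--Simons--Schr\"odinger equation \cite{KKO}. There the rate is set by a power-like singularity or tail, which acts on a static soliton. The soliton $e^{it}Q$ oscillates, and we use another mechanism.

The idea of the proof is as follows. A star of radius $\lambda(t)$, whose charge falls short of $\Nc$ by $d(t)$, moves approximately according to
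\begin{equation} \label{eq-ode}
2\kappa \lambda \ddot\lambda = \kappa \dot\lambda^2 + d ,
\end{equation}
with a constant $\kappa>0$. We control $d(t)$ by sending wave packets through the star. A packet has amplitude $\mu$, wavelength slightly below $\lambda$, and two frequencies in the ratio $1:2$. Its kinetic energy is roughly $\mu^2/\lambda$. By resonance it changes the charge of the star at {\em third} order in $\mu$, whereas radiation damping of the type studied in \cite{SW} is of fourth order. To produce $\lambda=(T-t)^{2\nu}$ we need $\mu^3 \approx \dot\lambda^2$, and the packets then have finite total energy if $\nu>2$. We prove in Appendix A that the coupling constant of this resonance is not zero.

Two further features of (\ref{eq-bs}) enter. First, the kinetic energy is nonlocal, so that large distant packets leak into the tiny star. We cancel this leak to high order, in Appendix B, by constructing solutions in a Coulomb field that are flat at the singular point. Flat radiation is an idea of Bourgain and Wang \cite{BW}. Second, the collapsed charge $\Nc$ exceeds the critical Coulomb coupling $2/\pi$ of \cite{He}. It can therefore bind a faint cloud, and this cloud makes the energy negative. We also use standard tools: the backward construction by compactness \cite{Me}, modulation theory \cite{We,RS,KLR}, localized virial identities (see \cite{BHL} for nonlocal equations), and nonlinear geometric optics \cite{JMR}.

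Several questions remain open. Our data are built from rapidly oscillating packets, and we claim no more regularity than $H^{1/2}$. For smooth data we only exclude bounds that are locally uniform in $H^{1/2}$; see Theorem \ref{th-cons}. We do not know which exponents $\nu \leq 2$ occur, or whether a single solution can blow up faster than every power. The generic rate may well be of log-log type.

\subsubsection*{Notation}
The scalar product $\ip{\cdot}{\cdot}$ is antilinear in its first entry, $\|\cdot\|_p$ is the $L^p$-norm, $\jp{y}=(1+y^2)^{1/2}$, and $y_+=\max\{y,0\}$. We write $A \lesssim B$ for $A \leq CB$. On the line, $D=-i\partial_x$, $D_m=\sqrt{D^2+m^2}$, $\Lambda=\frac12+x\partial_x$, and $\Odd f(x)=f(x)-f(-x)$.

\section{Main Results}

By a solution of (\ref{eq-bs}) we mean the unique maximal solution $u \in C^0([0,T);H^{1/2}(\RR^3))$ constructed in \cite{Le}.

\subsection{Blow-Up at a Prescribed Rate}

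\begin{theorem} \label{th-main}
Let $m \geq 0$, $\nu>2$ and $\eps>0$. Then (\ref{eq-bs}) has a spherically symmetric solution $u$, with $T<\infty$ and
\[ \En(u_0)<0, \qquad \Nc<\Nn(u_0)<\Nc+\eps, \]
which blows up in the following way. There are $u_* \in H^{1/2}(\RR^3)$, real numbers $\lambda(t)>0$ and $\gamma(t)$, and a constant $c>0$ such that, as $t \nearrow T$,
\begin{equation} \label{eq-profile}
u(t)-\frac{e^{i\gamma(t)}}{\lambda(t)^{3/2}}\, Q\Big( \frac{\cdot}{\lambda(t)} \Big) \to u_* \quad \mbox{in $H^{1/2}(\RR^3)$}, \qquad \frac{\lambda(t)}{(T-t)^{2\nu}} \to c .
\end{equation}
In particular, (\ref{eq-rate}) holds with $C=(\Nc/c)^{1/2}$.
\end{theorem}

\begin{remarks*}
1) By (\ref{eq-profile}), we have $\Nn(u_0)=\Nc+\Nn(u_*)$ and $|u(t)|^2 \rightharpoonup \Nc \delta_0+|u_*|^2$. So exactly the critical charge collapses, and it does so with profile $Q$, as expected in \cite{LL}.

2) The collapsing star has positive energy, which tends to zero. The total energy is negative because of the attraction between $u_*$ and the point charge $\Nc\delta_0$. For a short-range interaction there is no such term.
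\end{remarks*}

\subsection{Two Consequences}

The first consequence concerns the smooth data treated in \cite{FL}. The second sharpens the instability of the solitary wave $e^{it}Q$ proved there.

\begin{theorem} \label{th-cons}
Let $\eps>0$.

(i) Let $m \geq 0$ and $a>0$. There is a sequence of spherically symmetric data $u_0^k \in C_c^\infty(\RR^3)$, convergent in $H^{1/2}$, with $\sup_k \En(u_0^k)<0$ and $\Nn(u_0^k)<\Nc+\eps$, whose solutions $u^k$ and blow-up times $T_k<\infty$ satisfy
\[ \lim_{k \to \infty}\ \sup_{0 \leq t<T_k} \min\{1,T_k-t\}^{a}\, \|u^k(t)\|_{H^{1/2}}=\infty . \]

(ii) Let $m=0$ and $\nu>2$. Then the solution in Theorem \ref{th-main} can be chosen such that $\|u_0-Q\|_{H^{1/2}}<\eps$.
\end{theorem}

\section{Proof of Main Results}

\subsection{Proof of Theorem \ref{th-main}}

The proof has seven steps. We reverse time, using $u(t) \mapsto \overline{u(T-t)}$, and construct a solution on $(0,T]$ that emerges from a singularity at $t=0$. The scaling $u \mapsto a^{3/2}u(at,ax)$ replaces $m$ by $am$ and preserves $\Nn$ and the sign of $\En$. We may therefore assume that $m \in [0,1]$ is as small as we wish.

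\subsubsection*{Step 1: Preliminaries}

{\em Reduction to the line.} We identify a spherically symmetric $u$ with the odd function $\psi(x)=\sqrt{2\pi}\,x\,u(|x|)$ on $\RR$. This preserves all $H^s$-norms. By Newton's theorem, (\ref{eq-bs}) becomes
\begin{equation} \label{eq-1d}
i\dt\psi=D_m\psi-\Phi[|\psi|^2]\psi, \qquad \Phi[\rho](x):=\int_\RR \frac{\rho(y) \dd y}{\max\{|x|,|y|\}} ,
\end{equation}
and $2\En$ becomes $E_m(\psi)=\ip{\psi}{D_m\psi}-\frac12\int\Phi[|\psi|^2]|\psi|^2$. From now on wave functions are odd and densities are even. We put
\[
\Phi_0[\rho]=\Phi[\rho]-\Phi[\rho](0), \qquad [\rho]=\int\frac{|\rho|}{|y|}, \qquad \|f\|_\ell^2=\|f\|_2^2+\ell\,\||D|^{1/2}f\|_2^2 .
\]
Note that $\Phi_0[\rho](x)$ depends only on the values of $\rho$ on $[-|x|,|x|]$.

If $h$ is even and $|h|+|xh'| \leq 1$, then multiplication by $h$ is bounded on odd functions in $L^2$ and, by Hardy's inequality, in $\dot H^1$. By interpolation, $\|hf\|_\ell \lesssim \|f\|_\ell$. Hence
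\begin{equation} \label{ineq-mult}
\begin{gathered}
\|\Phi[\rho]f\|_\ell+\|\Phi_0[\rho]f\|_\ell \lesssim [\rho]\,\|f\|_\ell, \\
\|\Phi[\rho]f\|_\ell \lesssim r^{-1}\|\rho\|_1\|f\|_\ell \quad \mbox{if $f=0$ on $[-r,r]$}.
\end{gathered}
\end{equation}
We combine this with $[\bar fg] \leq \|f\|_2\|g/x\|_2$ and with Kato's inequality $[|f|^2] \leq \frac\pi2\ip{f}{|D|f}$.

{\em The ground state.} The function $Q$ is an optimizer in the inequality
\begin{equation} \label{ineq-GN}
\int \big( \frac{1}{|x|} \ast |u|^2 \big)|u|^2 \leq \frac{2}{\Nc}\,\Nn(u)\,\ip{u}{\sqrt{-\Delta}\,u},
\end{equation}
and $\ip{Q}{\sqrt{-\Delta}\,Q}=\Nc$. It is spherically symmetric and decreasing, it lies in every $H^s$, and it is $O(|x|^{-4})$; see \cite{LY,FrL}. All its derivatives are $O(|x|^{-4})$ as well. Indeed, they are $O(|x|^{-7/2})$ by interpolation, and one can then differentiate (\ref{eq-Q}), since the kernel of $(\sqrt{-\Delta}+1)^{-1}$ is integrable and $O(|x|^{-4})$. We set
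\[
q(y)=\sqrt{2\pi}\,Q(|y|), \quad R=yq, \quad W=\Phi[R^2], \quad \phi(y)=\int_0^y(W-1) .
\]
Then $|D|R=(W-1)R$, and the derivatives of $R$ are $O(\jp{y}^{-3})$. As $y \to +\infty$ we have, also for the derivatives,
\begin{equation} \label{eq-asy}
W=\Nc/y+O(y^{-6}), \qquad \phi=\Nc\log y-y+\phi_\infty+O(y^{-5}) .
\end{equation}
Let $\Xx f=\Phi[Rf]R$, $\Ll_-=|D|+1-W$ and $\Ll_+=\Ll_--2\Xx$. For $\xi=\xi_1+i\xi_2$ let $\Ll\xi=\Ll_+\xi_1+i\Ll_-\xi_2$. The function $e^{is}(R+\xi(s))$ solves (\ref{eq-1d}) with $m=0$ if and only if $i\partial_s\xi=\Ll\xi-\Rr(\xi)$, where
\[
\Rr(\xi)=\Phi[|\xi|^2]R+\Phi[2R\re\xi+|\xi|^2]\xi .
\]
We denote the quadratic part of $\Rr$ by $\Rr_2$.

By \cite[Theorem 1.3]{CGWY}, the kernels of the corresponding operators on $\RR^3$ are spanned by $\partial_1Q,\partial_2Q,\partial_3Q$ and by $Q$. In our setting this says that $\ker\Ll_+=\{0\}$ and $\ker\Ll_-=\RR R$. Also, $\Ll_- \geq 0$, $\Ll_+\Lambda R=-R$, and $\Ll_+ \geq 0$ on $R^\perp$ by (\ref{ineq-GN}). Let $S \perp R$ solve $\Ll_-S=\Lambda R$, and let $\kappa=\ip{S}{\Lambda R}>0$. From $S=(|D|+1)^{-1}(\Lambda R+WS)$ we get $S \in H^1$ and $\Lambda S \in L^2$.

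If $f \perp R$ and $\ip{f}{\Ll_+f}=0$, then $\Ll_+f \in \RR R$, so $f \in \RR\Lambda R$. Hence $\Ll_+>0$ on $\{R,S\}^\perp$. Since the potential terms are relatively compact, we obtain
\begin{equation} \label{ineq-coer}
\|\xi\|_{H^{1/2}}^2 \lesssim \re\ip{\xi}{\Ll\xi}+\ip{\xi_1}{R}^2 \quad \mbox{if $\xi_1 \perp S$ and $\xi_2 \perp R$}.
\end{equation}
For every $\xi$, the Cauchy--Schwarz inequality for $\Ll_-$ gives
\begin{equation} \label{ineq-CS}
\re\ip{\xi}{\Ll\xi} \geq \kappa^{-1}\ip{\xi_2}{\Lambda R}^2-C\|\xi\|_2\,|\ip{\xi_1}{R}| .
\end{equation}

{\em Scales.} The intended radius, its speed up to a factor $2\nu$, and the charge deficit required by (\ref{eq-ode}) are
\[
\ell(t)=t^{2\nu}, \qquad b(t)=\ell/t, \qquad d_0(t)=4\kappa\nu(\nu-1)\,b^2 .
\]
Let $\alpha=\min\{1,(\nu-2)/3\}$, so that $b^{1/3} \leq t^{1+2\alpha}$. We fix a large number $p$, depending on $\nu$, and put $\sigma=1/(2p)$. The $n$-th packet will reach the origin at time $t_n=n^{-p}$. With $\ell_n=\ell(t_n)$ and $b_n=b(t_n)$, its amplitude $\mu_n$ and its time window $I_n$ are defined by
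\[
\mu_n^3=n\big(d_0(t_n)-d_0(t_{n+1})\big), \qquad I_n=\{t: |t-t_n| \leq t_nb_n^{1/2}\} .
\]
Thus $\mu_n$ is comparable to $b_n^{2/3}$, and the windows are disjoint for large $n$.

We use two conventions. First, $A \preceq B$ means $A \leq Cn^{C_0}B$, where $C_0$ is an absolute constant. Here $n$ is the index of the packet in question, or $n=t^{-1/p}$ in a statement about time $t$. As $p$ is large, the factor $n^{C_0}$ is absorbed by $t^\alpha$. Second, an error attached to the $n$-th packet is called {\em negligible} if it can be made $O(t_n^K)$ in $H^K$, together with $K$ time derivatives, for any given $K$, by carrying the expansions below far enough. One sufficiently large $K$, depending on $\nu$, will do. It affects $C$ but not $C_0$.

The expansions rest on Taylor's formula for the symbol. If $a \in C_c^\infty$ and $|k|$ is large, then $e^{ikx}D_m(ae^{-ikx})$ is a differential operator applied to $a$, up to an arbitrarily high power of $1/|k|$. For $m=0$ this operator is $|k|-\operatorname{sgn}(k)D$.

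\subsubsection*{Step 2: A Wave Packet that Removes Charge}

\begin{lemma} \label{lem-wave}
There is a real $f \in C_c^\infty(-1,1)$, and for each large $n$ there are functions
\[
\zeta_n^\pm(s,y)=\sum_{j=1,2}\Odd\big[a_j^\pm(s,y)\,e^{\mp ijn(s+y)}\big], \qquad \zeta_n=\zeta_n^++\zeta_n^-, \quad \zeta_n^\sharp=\zeta_n^+-\zeta_n^-,
\]
with the following properties.

(i) The amplitudes are supported in $|s+y| \leq n$ and satisfy, with all derivatives,
\[ a_j^+-f\big(\tfrac{s+y}{n}\big)e^{-i\phi(y)}=O(n^{-2}\jp{y_+}^{-6}), \qquad a_j^-=O(n^{-3}\jp{y}^{-6}) . \]
Up to a negligible error, $\Xx\zeta_n^\pm$ has the same form as $\zeta_n^\pm$, with amplitudes $O(\jp{y}^{-8})$.

(ii) Both $\zeta_n$ and $i\zeta_n^\sharp$ solve $i\partial_s\zeta=\Ll\zeta$ up to negligible errors, uniformly in $s \in \RR$.

(iii) For $b_n^{-1/2}/2 \leq s_0 \leq 2b_n^{-1/2}$,
\[ 2\int_{-s_0}^{s_0}\im\ip{\Rr_2(\zeta_n)}{\zeta_n^\sharp} \dd s=n^{-1}\big(1+O(n^{-1/2})\big) . \]
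\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-wave}]
We drop the index $n$. For (ii) it is enough to solve
\begin{equation} \label{eq-sys}
i\partial_s\zeta^\pm=\Ll_-\zeta^\pm-\Xx(\zeta^\pm+\overline{\zeta^\mp}),
\end{equation}
because this system is invariant under $(\zeta^+,\zeta^-) \mapsto (i\zeta^+,-i\zeta^-)$. Since $-(y\Phi[Rg])''=2qg$, we have, for $\omega=jn$ and up to any power of $1/\omega$,
\begin{equation} \label{eq-exch}
y\,\Phi\big[R\Odd[ae^{-i\omega y}]\big]=\Odd\big[e^{-i\omega y}G_\omega a\big], \qquad G_\omega a=2\sum_{k \geq 0}(k+1)\,\omega^{-k-2}D^k(qa) .
\end{equation}
To control the remainder, note that the bounded odd solution of $-h''=g$ obeys $|h(y)| \leq \min\{|y|\,\|g\|_1,\|yg\|_1\}$. With $a=a_j^+$ and $a'=\overline{a_j^-}$, the system (\ref{eq-sys}) becomes
\begin{align*}
\big(i(\partial_s-\partial_y)+\phi'\big)a&=-qG_\omega(a+a'), \\
\big(2\omega+i(\partial_s+\partial_y)-\phi'\big)a'&=qG_\omega(a+a') .
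\end{align*}
We solve it in powers of $1/\omega$, starting from $a=f((s+y)/n)e^{-i\phi(y)}$ and $a'=0$. At each order the right sides are known and are $O(\jp{y}^{-8})$. The second equation gives the next term of $a'$ algebraically. The first gives the next term of $a$ by integration from $y=+\infty$ along the lines $s+y=\mathrm{const}$. Truncating at a high order, we obtain (i) and (ii).

For (iii) we use $\zeta^\sharp=\zeta-2\zeta^-$ and the symmetry of $\Phi$ to write
\begin{equation} \label{eq-cubic}
\im\ip{\Rr_2(\zeta)}{\zeta^\sharp}=\int|\zeta|^2\im\Phi[R\zeta^\sharp]-4\im\ip{\Phi[R\re\zeta]\zeta}{\zeta^-} .
\end{equation}
Let $\theta_j=jny+\phi(y)$, $\zeta^0_j=-2if(s/n)e^{-ijns}\sin\theta_j$ and $h(y)=\jp{y}^{-3}\min\{n,1/|y|\}$. By (i) and (\ref{eq-exch}) we have, up to negligible errors,
\[
\zeta=\zeta^0_1+\zeta_2^0+O(\jp{y}/n), \quad \Phi[R\zeta^+]=\frac{2q}{y}\sum_{j}\frac{\zeta_j^0}{(jn)^2}+O(n^{-3}h), \quad \Phi[R\zeta^-]=O(n^{-3}h) .
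\]
All integrands vanish unless $|s| \leq n+|y|$, and the integral of $h$ over this region is $O(n\log n)$. Up to $O(n^{-2}\log n)$, the time integral of (\ref{eq-cubic}) is therefore
\[
\im\iint|\zeta_1^0+\zeta_2^0|^2\,\frac{2q}{y}\sum_j\frac{\zeta_j^0}{(jn)^2} \dd y \dd s .
\]
Every term of the product oscillates in $s$ and contributes $O(n^{-\infty})$, except for
\[ \zeta_1^0\,\overline{\zeta_2^0}\,\zeta_1^0=-8i\,f(s/n)^3\sin^2\theta_1\sin\theta_2 . \]
Now $4\sin^2\theta_1\sin\theta_2=2\sin\theta_2-\sin(2\theta_1+\theta_2)+\sin\phi$. The first two terms give Dirichlet integrals, so that
\begin{equation} \label{def-gamma}
\int_\RR\frac qy\sin^2\theta_1\sin\theta_2 \dd y=\frac{g_0}{2}+O(1/n), \qquad g_0:=\frac\pi2q(0)+\int_0^\infty q\,\frac{\sin\phi}{y} \dd y .
\end{equation}
The left side of (iii) thus equals $-16g_0n^{-1}\int f^3+O(n^{-2}\log n)$. By Lemma \ref{lem-sign} in Appendix A we have $g_0>0$, and we choose $f$ with $-16g_0\int f^3=1$.
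\end{proof}

\subsubsection*{Step 3: The Radiation Field}

We fix large integers $n_0<n_1$ and use the packets with $n_0 \leq n \leq n_1$. Put $T=t_{n_0}$ and $t_*=t_{n_1+1}$. The packets depend on parameters
\begin{equation} \label{eq-par}
\lambda_n \in [\ell_n/2,2\ell_n], \qquad c_n \in \mathbb{C}, \quad |c_n| \leq 1,
\end{equation}
which are chosen in Step 4. Everything in this step is continuous in the parameters. All constants are independent of them and of $n_0$, $n_1$ and $m$. We write $o(1)$ for quantities that tend to zero as $n_0 \to \infty$, uniformly in the rest. Let
\[
z_n(t,x)=c_n\mu_n\lambda_n^{-1/2}e^{is}\zeta_n(s,y), \qquad s=(t-t_n)/\lambda_n, \quad y=x/\lambda_n .
\]
This function lives in the shell $||x|-|t-t_n|| \leq n\lambda_n$. It satisfies $\|z_n\|_{\ell_n} \preceq \mu_n$, and hence $\|z_n\|_{H^{1/2}} \preceq t_n^{(\nu-2)/3}$. This is where $\nu>2$ is used. It gives
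\begin{equation} \label{ineq-sum}
\sum_n\|z_n\|_{H^{1/2}}=o(1), \qquad \sum_{t_n \leq 20t}\|z_n\|_{\ell(t)} \preceq b(t)^{2/3} .
\end{equation}

For $t \ll t_n$, the errors made by $z_n$ are large compared with $b(t)$. We therefore replace $z_n$ by a more accurate packet at early times.

\begin{lemma} \label{lem-ext}
There are functions $Y_n$ on $0 \leq t \leq t_n/2$, supported in the same shells as $z_n$, such that
\begin{equation} \label{eq-Yn}
i\dt Y_n=D_mY_n-\Big(\frac{M_n}{|x|}+\Phi[|Y_n|^2]\Big)Y_n
\end{equation}
up to a negligible error. Here $M_n=\Nc+\sum_{j>n}N_j$ and $N_j=\Nn(Y_j(0))$. Moreover, $\|Y_n-z_n\|_{\ell_n} \preceq \mu_nb_n$ and $|\dt^i\partial_x^jY_n| \lesssim t_n^{-(2\nu+1)(i+j)}$, and $\Nn(Y_n(t))-N_n$ is negligible.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-ext}]
We proceed downwards from $n=n_1$, so that $M_n$ is known and $M_n-\Nc \preceq \mu_n^2$. It suffices to work on $x>0$. Let $\tau=t/t_n$, $\theta=(x+t-t_n)/\lambda_n$ and $\varsigma=\theta/n$. A {\em train of size $\delta$} is a finite sum
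\[ \lambda_n^{-1/2}\sum_{j \in \mathbb{Z}}a_j(\tau,\varsigma)\,e^{-i(jn-1)\theta}, \]
in which the $a_j$ are supported in $|\varsigma|<1$ and all their derivatives are $O(\delta)$. No frequency $k=jn-1$ vanishes, and $t_n/x$ is a smooth bounded function of $(\tau,\varsigma)$.

Up to negligible errors, the operator $t_n(i\dt-D_m+\Nc/x)$ acts on $a_j$ as
\[
i\partial_\tau+\frac{\Nc t_n}{x}+O(t_n\lambda_n) \quad \mbox{if $k>0$}, \qquad \frac{t_n}{\lambda_n}\big(2k+O(1/n)\big) \quad \mbox{if $k<0$},
\]
where the $O$-terms are differential operators. If $g_1,g_2,g_3$ are trains of sizes $\delta_1,\delta_2,\delta_3$, then $t_n\Phi[\bar g_1g_2]g_3$ is a train of size $\preceq \delta_1\delta_2\delta_3$, up to a negligible error. To see this, write $\Phi[\rho]=\frac2x\int_0^x\rho+2\int_x^\infty\rho/y$ and integrate the oscillating terms by parts.

We start from the train with
\[ a_1=a_2=c_n\mu_n f(\varsigma)\,(x/\lambda_n)^{-i\Nc}e^{-i\phi_\infty} . \]
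By Lemma \ref{lem-wave}(i) and (\ref{eq-asy}), it differs from $z_n$ by $\preceq \mu_nb_n^5$. Its amplitudes are annihilated by $i\partial_\tau+\Nc t_n/x$. So $t_n$ times its error in (\ref{eq-Yn}) is a train of size $\preceq \mu_n(\mu_n^2+t_n\lambda_n) \lesssim \mu_nb_n$.

An error of size $\delta$ can be removed by a correction of size $\delta$. For $k>0$ we solve the ordinary differential equation in $\tau$, and for $k<0$ we divide by $2kt_n/\lambda_n$. The new error has size $\delta/n$. After finitely many corrections it is negligible. The last claim follows from (\ref{eq-Yn}), because the potential is real.
\end{proof}

In particular, (\ref{ineq-sum}) holds for the $Y_n$ too. Let $\chi$ be smooth, with $\chi=1$ on $[0,\frac18]$ and $\chi=0$ on $[\frac14,\infty)$. Put $\chi_n=\chi(t/t_n)$ and $\tilde\chi_n=\chi(t/2t_n)$. The outer packets create a potential that is constant in space on the $n$-th shell. We account for it by the phase $\Gamma_n(t)=\sum_{j<n}\int_0^t\Phi[|Y_j|^2](0)$, and define
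\begin{gather*}
Y=\sum_n\chi_ne^{i\Gamma_n}Y_n, \qquad Y^\bullet=\sum_n\chi_n'e^{i\Gamma_n}Y_n, \\
U=\frac{\Nc}{|x|}+\sum_n\Big(\tilde\chi_n\Phi[|Y_n|^2]+(1-\tilde\chi_n)\frac{N_n}{|x|}\Big) .
\end{gather*}
The shells of the $Y_n$ are disjoint. On the support of $\chi_nY_n$ we therefore have $U=M_n/|x|+\Phi[|Y_n|^2]+\Gamma_n'$, up to a negligible error. Hence
\[ \mathsf{r}:=(i\dt-D_m+U)Y-iY^\bullet \]
is a sum of negligible terms, one for each packet. This is the leak mentioned in the introduction. It is small, but it does not tend to zero with $t$. It is removed by the next lemma, which we prove in Appendix B. Fix an integer $L \geq 4\nu$, so that $t^L \leq b^2$, and let $H=|D|-\Nc/|x|$.

\begin{lemma} \label{lem-flat}
Let $k_*$ be a large integer. There is an odd $w_* \in C_c^\infty(\RR\setminus\{0\})$ with $\ip{w_*}{Hw_*}<0$ and with the following property. If $\delta>0$ is small, and if then $m$ is small and $n_0$ is large, there is a polynomial $w=\sum_{l \leq L}t^lw_l$ such that
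\begin{equation} \label{eq-w}
\big\|(i\dt-D_m+U)w+\Phi_0[|Y+w|^2-|Y|^2](Y+w)+\mathsf{r}\big\|_{H^1} \lesssim t^L .
\end{equation}
The $w_l$ are bounded in $H^{k_*}$ and vanish to order $k_*$ at $x=0$. Moreover, $\|w_0-\delta w_*\|_{H^1} \lesssim \delta^3$.
\end{lemma}

Let $\Theta$ be smooth and even, with $\Theta=0$ on $[0,\frac12]$ and $\Theta=1$ on $[1,\infty)$. Let $\Gamma(t)=\int_0^t\Phi[|Y|^2](0)$. The radiation field is
\[
Z=X+\sum_n(1-\chi_n)z_n, \qquad X=e^{-i\Gamma}\big(Y+\Theta(x/t)\,w\big) .
\]
Its distant part is $\Zb=Z-z_n$ if $t \in I_n$, and $\Zb=Z$ if $t$ is in no window. We set
\[
r(t)=\min\big(\{t\}\cup\{|t-t_n|: t \notin I_n\}\big), \qquad \vartheta(t)=1+t^{1+\alpha}/r(t) .
\]
Then $r \gtrsim tb^{1/2}$ and $\int_{t/2}^t 1/r \preceq 1$, so that $\int_0^t\vartheta \lesssim t$. On $I_n$ we have $r \gtrsim t/n$ and $\vartheta \lesssim 1$.

\begin{lemma} \label{lem-rad}
For $0<t \leq T$, the field $\Zb$ vanishes on $|x| \leq r/2$, and $\|\Zb/|x|\|_\ell \lesssim \vartheta$. It solves
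\begin{gather*}
i\dt\Zb=D_m\Zb-\Big(\frac{\Nc}{|x|}+\Phi_0[|\Zb|^2]\Big)\Zb+\Psi, \\
\|\Psi\|_\ell \lesssim \vartheta b, \qquad \|\Psi\|_{L^2(|x| \leq r/2)} \lesssim b^2 .
\end{gather*}
Moreover, $\|Z(t)-\delta w_*\|_{H^{1/2}} \leq C\delta^3+o(1)$. As $t \to 0$, $Z(t)$ tends to $Z(0):=Y(0)+w_0$ in $H^{1/2}$, uniformly in $n_1$ and in the parameters.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-rad}]
All claims except the equation follow from the supports, from (\ref{ineq-sum}) and from $\sum_n\|\chi_nY_n/|x|\|_\ell \lesssim 1$. For the equation, add the definition of $\mathsf{r}$ to (\ref{eq-w}) and insert the cutoff $\Theta$. As $k_*$ is large, this costs $O(t^L)$. We obtain
\[
(i\dt-D_m+U+\Phi_0[|X|^2-|Y|^2]-\Gamma')X=ie^{-i\Gamma}Y^\bullet+O(b^2) \quad \mbox{in $H^{1/2}$}.
\]
Write $z'=\Zb-X$. Apart from this $O(b^2)$, and from negligible errors of packets with $t_n \leq 8t$, the function $\Psi$ consists of the following terms. Each of them vanishes on $|x| \leq r/2$, and we estimate it in $\|\cdot\|_\ell$ by (\ref{ineq-mult}) and (\ref{ineq-sum}).

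(a) The term $(\Nc/|x|+\Phi[|Y|^2]-U)X$. Only packets with $t_n \leq 8t$ contribute to this potential, so the norm is $\preceq b^{4/3}/t$.

(b) The term $i\sum_n\chi_n'(e^{i(\Gamma_n-\Gamma)}Y_n-z_n)$. Where $\chi_n' \neq 0$ we have $|\Gamma_n-\Gamma| \preceq \mu_n^2$. By Lemma \ref{lem-ext}, the norm is $\preceq b^{5/3}/t$.

(c) The terms $(1-\chi_n)(i\dt-D_m+\Nc/|x|)z_n$ with $t \notin I_n$. The part coming from $D_m-|D|$ is $\preceq \ell_n\|z_n\|_\ell$. By Lemma \ref{lem-wave} and (\ref{eq-asy}), the rest is $\preceq \lambda_n^{-1}|s|^{-6}\|z_n\|_\ell$, where $|s| \gtrsim b_n^{-1/2}$. The sum is $\preceq b^{5/3}/r$.

(d) The terms $\Phi_0[|X|^2]z'$ and $\Phi_0[|\Zb|^2-|X|^2]\Zb$. Since $z'$ is supported in $|x| \leq 9t$, only the part of $X$ in this region enters the densities. The norms are $\preceq b^{4/3}/r$.

Since $b^{1/3} \leq t^{1+2\alpha}$, each bound is $\lesssim \vartheta b$.
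\end{proof}

\subsubsection*{Step 4: Tuning the Packets to the Star}

Let $V_0(t)=\Phi[|\Zb|^2](0)$, which is bounded. We consider
\begin{equation} \label{eq-gauge}
i\dt\psi=D_m\psi-(\Phi[|\psi|^2]-V_0)\psi .
\end{equation}
Multiplication by $\exp(i\int_{t_*}^tV_0)$ turns its solutions into solutions of (\ref{eq-1d}). We write $\psi=v+Z$ and prescribe, at $t=t_*$,
\[
v=\ell^{-1/2}(aR-2i\nu bS)(x/\ell), \qquad \mbox{with $a=1+O(b^2)$ such that $\Nn(v)=\Nc-d_0$}.
\]
The data lie in $H^1$, and so does the solution. This justifies the computations below. We define the force on the star and its charge deficit by
\[
F=i\dt v-|D|v+\Phi[|v|^2]v, \qquad d=\Nc-\Nn(v) .
\]
As long as $v$ stays close to a rescaled ground state, the implicit function theorem gives
\[
v=e^{i\gamma}\lambda^{-1/2}(R+\eta)(x/\lambda), \qquad \eta=\eta_1+i\eta_2, \quad \eta_1 \perp S, \quad \eta_2 \perp R .
\]

To measure the speed $\dot\lambda$ we use a localized dilatation. Take smooth even functions with $\varphi_1^2+\varphi_2^2=1$, where $\varphi_1$ has compact support and equals $1$ on $[-1,1]$. Set
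\[
\varphi_\varrho(x)=\int_0^x\varphi_1(x'/\varrho)^2 \dd x', \quad A_\varrho=\tfrac12(\varphi_\varrho D+D\varphi_\varrho), \quad \beta=\frac{\ip{v}{A_\varrho v}}{2\kappa},
\]
with $\varrho=\ell b^{-3/4}$. We also put $A_\infty=-i\Lambda$. With a large constant $C_*$, fixed in Step 6, let
\[
B(t)=\frac{\|\eta\|_{H^{1/2}}}{C_*b}+\Big|\frac\lambda\ell-1\Big|+\Big|\frac{\beta}{2\nu b}-1\Big|+\int_{t_*}^t\frac{\|F\|_\ell}{b} .
\]
Then $B(t_*) \leq 1/4$; see (\ref{eq-beta}) below. Let $T'$ be the first time at which $t+\sup_{[t_*,t]}B=1/2$, and let $T'=T$ if this does not happen before $T$. The solution and its decomposition exist beyond $T'$. The function that defines $T'$ is strictly increasing in $t$, so $T'$ depends continuously on the parameters (\ref{eq-par}). With $\tau_n=\min\{t_n,T'\}$, the formulas
\begin{equation} \label{eq-fix}
\lambda_n^{\rm new}=\ell_n\,\frac{\lambda(\tau_n)}{\ell(\tau_n)}, \qquad c_n^{\rm new}=\exp\Big(i\gamma(\tau_n)+i\,\frac{t_n-\tau_n}{\lambda_n}\Big)
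\end{equation}
therefore define a continuous map of the compact convex set (\ref{eq-par}) into itself. By Brouwer's theorem it has a fixed point. We use these parameters from now on. In Steps 5 and 6 we work on $[t_*,T']$ and show that $T'=T$.

On this interval $\|\eta\|_{H^{1/2}} \lesssim b$. The equation for $\eta$ is
\[
i\lambda\dt\eta=\big(i\dot\lambda\Lambda+\lambda\dot\gamma-1\big)(R+\eta)+\Ll\eta-\Rr(\eta)+\lambda\tilde F,
\]
where $\tilde F$ is $F$ in the rescaled variables. Pairing its imaginary part with $S$ and its real part with $R$, we find
\begin{equation} \label{eq-mod}
\dot\lambda=-\kappa^{-1}\ip{\eta_2}{\Lambda R}+O(b^2+\ell\|F\|_2), \qquad \lambda\dot\gamma=1+O(b+\ell\|F\|_2) .
\end{equation}
Let $t \in I_n$ and $s=(t-t_n)/\lambda_n$. Since $t \leq T'$, we have $|\tau_n-t_n| \leq |t-t_n|$. Integrating (\ref{eq-mod}) from $\tau_n$ to $t$, and using (\ref{eq-fix}) and $B \leq 1$, we get
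\begin{equation} \label{ineq-drift}
|\lambda/\lambda_n-1| \lesssim b\jp{s}, \qquad |e^{i\gamma}-c_ne^{is}| \lesssim b\jp{s}^2 .
\end{equation}
Thus each packet meets the star for which it was designed.

\subsubsection*{Step 5: Exchange of Charge}

We call a function $\omega$ on $[t_*,T']$ {\em small} if $\int_{t_*}^t|\omega| \lesssim t^\sigma$ for all $t$.

\begin{lemma} \label{lem-int}
The functions $\|F\|_\ell/b$ and $|d-d_0|/(tb^2)$ are small.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-int}]
{\em Distant radiation.} Let $g=\psi-\Zb$. This is $v+z_n$ on $I_n$, and it is $v$ outside the windows. By (\ref{eq-gauge}) and Lemma \ref{lem-rad}, we have $i\dt g=|D|g-\Phi[|g|^2]g+F'$, where
\begin{align*}
F'={}&(D_m-|D|)g-\Phi_0[|\Zb|^2]g-\Phi[2\re\bar g\Zb](g+\Zb) \\
&-\big(|x|\Phi[|g|^2]-\Nc\big)\frac{\Zb}{|x|}-\Psi .
\end{align*}
The exterior part $g^o=\Theta(2x/r)g$ does not contain $z_n$. Hence $\|g^o\|_\ell \lesssim b+(\ell/r)^{5/2} \lesssim b$. Also $|\Nn(g)-\Nc| \lesssim b$, since $z_n$ is orthogonal to the rescaled ground state up to a negligible error.

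We estimate the terms of $F'$ in turn. The first is $O(b)$, because $0 \leq D_m-|D| \leq \min\{1,|D|^{-1}\}$, because $|D|^{-1}R \in H^{1/2}$, and because $z_n$ has frequencies above $1/\ell$. In the second term we may replace $g$ by $g^o$. In the third, $[\bar g\Zb] \leq \|g^o\|_2\|\Zb/x\|_2$. In the fourth, the factor
\[ h=|x|\Phi[|g|^2]-\Nc=\Nn(g)-\Nc-\int_{|x'|>|x|}\Big(1-\frac{|x|}{|x'|}\Big)|g(x')|^2 \dd x' \]
satisfies $|h|+|xh'| \lesssim b$ on $|x| \geq r/2$. Together, these bounds give the first of the estimates
\begin{equation} \label{ineq-far}
\|F'\|_\ell \lesssim \vartheta b, \qquad \Big|\frac{\mathrm{d}}{\mathrm{d}t}\Nn(g)\Big|=2|\im\ip{g}{F'}| \lesssim \vartheta b^2 .
\end{equation}
For the second, note that terms given by a symmetric operator applied to $g$ drop out. The others are supported where $g=g^o$, up to $O(b^2)$.

{\em The force during a passage.} Outside the windows, $F=F'$. Now let $t \in I_n$, and write $\mu=\mu_n$, $\zeta=\mu\zeta_n$, $\zeta^-=\mu\zeta_n^-$ and $\zeta^\sharp=\mu\zeta_n^\sharp$. In the variables $(s,y)$ we define $\xi'$ and $\xi$ by
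\[
v=c_n\lambda_n^{-1/2}e^{is}(R+\xi'), \qquad \xi=\xi'+\zeta .
\]
Recall that $\mu$ is comparable to $b^{2/3}$ and that $|s| \lesssim b^{-1/2}$. Let $\Omega=\{||y|-|s|| \leq n\}$, which contains the support of $\zeta$. Define $\rho$ by $|R+\xi|^2=R^2+2R\re\zeta+\rho$. From (\ref{ineq-drift}), Lemma \ref{lem-wave}(i) and the decay of $R$ and $\Lambda R$ we obtain
\begin{equation} \label{ineq-list}
\begin{gathered}
\|\xi'\|_{H^{1/2}} \lesssim b\jp{s}^2, \qquad \|\xi'\|_{L^2(\Omega)} \preceq b, \qquad \|\rho\|_1 \preceq b\jp{s}, \\
\|R\|_{L^2(\Omega)} \preceq \jp{s}^{-3}, \qquad \|\zeta/y\|_2+\|\zeta^\sharp/y\|_2 \preceq \mu\jp{s}^{-1}, \qquad \|\zeta^-/y\|_2 \preceq \mu\jp{s}^{-7} .
\end{gathered}
\end{equation}
For the bound on $\rho$, note that $|v|$ does not depend on the phase $\gamma$. For $|s| \leq 2n$ we also have $[\rho] \preceq b$.

By Lemma \ref{lem-wave}(ii), the rescaled difference $\lambda_n(F'-F)$ equals, up to a negligible error,
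\[
\Phi[2R\re\zeta+\rho]\,\zeta+\Phi[|\zeta|^2+2\re\bar\xi'\zeta]\,(R+\xi')+\Phi[2R\re\zeta]\,\xi' .
\]
By (\ref{ineq-mult}) and (\ref{ineq-list}), its $H^{1/2}$-norm is $\preceq \mu^2\jp{s}^{-1}+\mu b$. Hence
\[ \int_{I_n}\|F-F'\|_\ell \dd t \preceq \mu^2+\mu b^{1/2} \lesssim b^{7/6} . \]
With (\ref{ineq-far}), this shows that $\|F\|_\ell/b$ is small.

{\em The charge after a passage.} Consider $\Pi(s)=\re\ip{\xi}{\zeta^\sharp}$. We have $i\partial_s\xi=\Ll\xi-\Rr(\xi)+\lambda_n\tilde F'$, where $\tilde F'$ is $F'$ in the present variables. The operator $\Ll$ is symmetric for the real scalar product, and $i\zeta^\sharp$ solves the linearized equation. So, up to negligible errors, $\re\ip{\zeta}{\zeta^\sharp}$ is constant and
\[
\partial_s\Pi=\im\ip{\Rr(\xi)-\lambda_n\tilde F'}{\zeta^\sharp} .
\]
By (\ref{ineq-far}), the term $\tilde F'$ contributes $\preceq \mu b|I_n| \lesssim b^{13/6}$ to the integral over the window. Next,
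\[
\Rr(\xi)-\Rr_2(\zeta)=\Phi[|\xi|^2-|\zeta|^2]R+\Phi[2R\re\zeta+\rho]\,\xi'+\Phi[\rho]\,\zeta .
\]
When the last term is paired with $\zeta^\sharp=\zeta-2\zeta^-$, only $\zeta^-$ contributes to the imaginary part. We use $|\Phi[\rho']| \leq \|\rho'\|_1/|y|$ for each density $\rho'$, together with (\ref{ineq-list}). The three terms then contribute at most
\[
(\mu b+b^2\jp{s}^4)\,\mu\jp{s}^{-4}+(\mu+b\jp{s})\,b\mu\jp{s}^{-1}+b\mu^2\jp{s}^{-6},
\]
in the sense of $\preceq$. The integral of this over the window is $\preceq b^{13/6}$. In the same way, $\int|\ip{\Rr_2(\zeta)}{\zeta^\sharp}| \dd s \preceq \mu^3$.

Finally, $\Nn(v)=\Nn(g)-2\re\ip{R+\xi}{\zeta}+\|\zeta\|_2^2$, and $\ip{R}{\zeta}$ is negligible. Replacing $\zeta$ by $\zeta^\sharp$ in the second entries, we get
\[
d=\Nc-\Nn(g)+2\Pi-\re\ip{\zeta}{\zeta^\sharp}+\mathrm{err}, \qquad |\mathrm{err}| \preceq \mu^2\jp{s}^{-6} .
\]
By (\ref{ineq-far}), $\Nn(g)$ varies by $O(b^{5/2})$ on $I_n$. Lemma \ref{lem-wave}(iii) now shows that across a complete window $d$ increases by
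\[
\mu_n^3n^{-1}\big(1+O(n^{-1/2})\big)=\big(d_0(t_n)-d_0(t_{n+1})\big)\big(1+O(t_n^\sigma)\big) .
\]
Summing over $n$ and using (\ref{ineq-far}) between the windows, we find $|d-d_0| \lesssim t^\sigma b^2$ outside the windows. Inside $I_n$ we have $|d-d_0| \preceq b^2+\mu^2\jp{s}^{-6}$, whence
\[ \int_{I_n}\frac{|d-d_0|}{tb^2} \dd t \preceq b^{1/2}+b^{1/3} . \]
Thus $|d-d_0|/(tb^2)$ is small as well.
\end{proof}

\subsubsection*{Step 6: Motion of the Star}

\begin{lemma} \label{lem-core}
If $C_*$ is large, and if then $n_0$ is large, we have $T'=T$. On $[t_*,T]$,
\[ \|\eta\|_{H^{1/2}} \lesssim b, \qquad |\lambda/\ell-1| \lesssim t^\sigma . \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-core}]
The letter $\omega$ stands for various small functions. Note that $b^{1/8}/t$ is small. Since $|\dot d| \lesssim \|F\|_2$, Lemma \ref{lem-int} gives $|d| \lesssim t^\sigma b$. Also, $|\ip{\eta_1}{R}| \lesssim |d|+b^2$.

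{\em Energy.} Expansion around $R$ gives
\begin{equation} \label{eq-G}
G:=\lambda E_0(v)-d=\re\ip{\eta}{\Ll\eta}+O(b^3) .
\end{equation}
Let $\bar\varrho=\varrho/\lambda$, which is comparable to $b^{-3/4}$. The decay of $R$ and of $|D|R$ yields
\begin{equation} \label{ineq-tail}
\|(A_\infty-A_{\bar\varrho})R\|_{H^1}+\|(A_\infty-A_{\bar\varrho})|D|R\|_2 \lesssim \bar\varrho^{-3/2} \lesssim b^{9/8} .
\end{equation}
Since $|\ip{\eta}{A_{\bar\varrho}\eta}| \lesssim \bar\varrho b^2$, we conclude from this and (\ref{eq-mod}) that
\begin{equation} \label{eq-beta}
\beta=-\kappa^{-1}\ip{\eta_2}{\Lambda R}+O(b^{5/4}), \qquad \dot\lambda=\beta+O(b^{5/4}+\ell\|F\|_2) .
\end{equation}
The force enters $\dot G$ only through its pairing with $\lambda(|D|-\Phi[|v|^2])v+v$. In the rescaled variables this function is $\Ll\eta-\Rr(\eta)$, which is $O(b)$ in $H^{-1/2}$. Therefore
\begin{equation} \label{eq-Gdot}
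\dot G=\frac{\dot\lambda}{\lambda}(G+d)+O(b\|F\|_\ell)=\frac\beta\lambda(G+d_0)+b^2\omega .
\end{equation}

{\em Virial identity.} We have
\[
2\kappa\dot\beta=\ip{v}{i[|D|,A_\varrho]v}+\int\varphi_\varrho\,\Phi[|v|^2]'\,|v|^2+\ip{v}{(\dt A_\varrho)v}+2\im\ip{A_\varrho v}{F} .
\]
The last two terms are $O(b^{5/4}/t+\|F\|_\ell)$. For $\varrho=\infty$, the first two terms add up to $E_0(v)=(G+d)/\lambda$. The cutoff changes the second term by $O(b^2/\varrho)$. It changes the first by $-\lambda^{-1}\ip{R+\eta}{\mathcal{C}(R+\eta)}$, where $\mathcal{C}=i[|D|,A_\infty-A_{\bar\varrho}]$. By (\ref{ineq-tail}), $\|\mathcal{C}R\|_2 \lesssim b^{9/8}$. Moreover, $|\ip{R}{\mathcal{C}R}| \lesssim \bar\varrho^{-4}$.

Write $\bar\varphi_j=\varphi_j(\cdot/\bar\varrho)$. In Fourier variables $(k,k')$, the operators $i[|D|,A_{\bar\varrho}]$ and $\frac12(\bar\varphi_1^2|D|+|D|\bar\varphi_1^2)$ have the kernel of multiplication by $\bar\varphi_1^2$, multiplied by
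\[ \frac{(k+k')^2}{2(|k|+|k'|)} \qquad \mbox{and} \qquad \frac{|k|+|k'|}{2}, \]
respectively. These factors differ by at most $|k-k'|$. So the two operators differ by $O(1/\bar\varrho)$ on $L^2$. Likewise $[|D|,\bar\varphi_j]=O(1/\bar\varrho)$. It follows that $\mathcal{C}=\bar\varphi_2|D|\bar\varphi_2+O(1/\bar\varrho)$, and hence
\begin{equation} \label{eq-vir}
2\kappa\dot\beta=\frac{G+d_0-\Kk}{\lambda}+b\,\omega, \qquad \Kk:=\ip{\bar\varphi_2\eta}{|D|\bar\varphi_2\eta} \geq 0 .
\end{equation}
The same commutator bounds and the decay of $W$ and $R$ give
\[ \re\ip{\eta}{\Ll\eta} \geq \re\ip{\bar\varphi_1\eta}{\Ll\bar\varphi_1\eta}+\Kk-Cb^2/\bar\varrho . \]
We apply (\ref{ineq-CS}) to $\bar\varphi_1\eta$ and use (\ref{eq-G}) and (\ref{eq-beta}). With $J:=G-\kappa\beta^2$, this yields
\begin{equation} \label{ineq-K}
0 \leq \Kk \leq J+C(b^{9/4}+b|d|) \leq J+tb^2|\omega| .
\end{equation}

{\em Monotonicity.} By (\ref{eq-Gdot}) and (\ref{eq-vir}), $\dot J=\beta\Kk/\lambda+b^2\omega$. Since $\beta>0$ and $|J| \lesssim b^2$, we deduce from (\ref{ineq-K}) that
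\[
\frac{\mathrm{d}}{\mathrm{d}t}\,\frac J\lambda=\frac{\beta}{\lambda^2}(\Kk-J)+\frac{b^2}{\ell}\,\omega \leq \frac{b^2}{\ell}\,|\omega| .
\]
The function $b^2/\ell$ is increasing, and $J(t_*)=O(b^{9/4})$ by the choice of the data. Hence $J \leq Ct^\sigma b^2$. By (\ref{ineq-coer}) and (\ref{eq-G}), it follows that
\[ \|\eta\|_{H^{1/2}}^2 \leq C_1\kappa\beta^2+Ct^\sigma b^2, \]
where $C_1$ does not depend on $C_*$. As $\beta \leq 3\nu b$, we can fix $C_*$ such that $\|\eta\|_{H^{1/2}} \leq C_*b/4$ for large $n_0$.

{\em The radius.} By (\ref{ineq-K}) we now have $|J|+\Kk \leq tb^2|\omega|$. So (\ref{eq-beta}) and (\ref{eq-vir}) reduce to a perturbation of (\ref{eq-ode}),
\[
\dot\lambda=\beta+\ell\omega, \qquad 2\lambda\dot\beta=\beta^2+4\nu(\nu-1)b^2+tb^2\omega .
\]
For $a_1=\sqrt{\lambda/\ell}-1$ and $a_2=\beta t^{1-\nu}/(2\sqrt\lambda)-\nu$, this system reads
\[
t\dot a_1=a_2-\nu a_1+t\omega, \qquad t\dot a_2=\nu(\nu-1)\big((1+a_1)^{-3}-1\big)-(\nu-1)a_2+t\omega .
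\]
The linearization at the origin has trace $1-2\nu<0$ and determinant $4\nu(\nu-1)>0$. Hence there is a Euclidean norm in which $\frac{\mathrm{d}}{\mathrm{d}t}|a| \lesssim |\omega|$ while $|a|$ is small. Since $|a(t_*)| \lesssim b^{1/4}$, a continuity argument gives $|a| \lesssim t^\sigma$.

Together with Lemma \ref{lem-int}, these bounds show that $B \leq \frac14+Ct^\sigma$ on $[t_*,T']$. For large $n_0$ this forces $T'=T$.
\end{proof}

\subsubsection*{Step 7: Completing the Proof of Theorem \ref{th-main}}

We first compute the energy at time $t_*$, as $n_1 \to \infty$. At this time $Z=\Zb$ and $r \gtrsim t_*/n_1$. We have $E_m(v)=O(b^2/\ell+b)$ and $[\bar vZ] \lesssim b$. Moreover,
\[ \ip{D_mv}{Z}=O(b\ell^{-1/2}), \qquad \int\Phi[|v|^2]|Z|^2=\Nc\,[|Z|^2]+O(b) . \]
Since $b\ell^{-1/2}=t^{\nu-1}$, all these errors tend to zero. By Lemma \ref{lem-rad},
\[
\limsup_{n_1 \to \infty}E_m(\psi) \leq \limsup_{n_1 \to \infty}\big(\ip{Z}{HZ}+m\|Z\|_2^2\big) \leq \delta^2\ip{w_*}{Hw_*}+C\delta^4+Cm+o(1) .
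\]
We choose first $\delta$ small, and then $m$ small and $n_0$ large. Then the right side is negative and $\Nn(Z(0)) \leq \eps/2$.

Let $\psi_k$ be the solution of (\ref{eq-1d}) on $[t_{k+1},T]$ obtained with $n_1=k$, and let $Z_k$ be its radiation field. The remainder $\eta$, in the original variables, is $O(t^{\nu-1})$ in $H^{1/2}$. By Lemmas \ref{lem-rad} and \ref{lem-core}, there are $\gamma_k(t)$ and $\lambda^k(t)=\ell(t)(1+O(t^\sigma))$ such that
\begin{equation} \label{eq-lim}
\big\|\psi_k(t)-e^{i\gamma_k}(\lambda^k)^{-1/2}R(\cdot/\lambda^k)-Z_k(0)\big\|_{H^{1/2}} \leq \epsilon(t),
\end{equation}
where $\epsilon(t)$ is bounded, does not depend on $k$, and tends to zero with $t$.

Thus $\psi_k$ is bounded in $H^{1/2}$, and $\dt\psi_k$ in $H^{-1/2}$, locally uniformly on $(0,T]$. Along a subsequence, $\psi_k(t) \rightharpoonup \psi(t)$ for every $t \in (0,T]$, and $Z_k(0) \rightharpoonup Z_*$. The embedding of $H^{1/2}_{\rm rad}(\RR^3)$ into $L^{12/5}(\RR^3)$ is compact. Hence the nonlinearity and the potential energy pass to the limit. So $\psi$ solves (\ref{eq-1d}), and $E_m(\psi(T)) \leq \liminf E_m(\psi_k)<0$. By (\ref{ineq-mult}) and Duhamel's formula, $\psi$ is continuous in $H^{1/2}$, and it is the solution of \cite{Le}.

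For each $t$, let $(\lambda(t),e^{i\gamma(t)})$ be a limit point of $(\lambda^k(t),e^{i\gamma_k(t)})$. By weak lower semicontinuity, (\ref{eq-lim}) holds for $\psi$, $\lambda$, $\gamma$ and $Z_*$. Letting $t \to 0$ gives $\Nn(\psi)=\Nc+\Nn(Z_*)<\Nc+\eps$. Also $\Nn(\psi)>\Nc$, by (\ref{ineq-GN}), since the energy is negative. Reversing time and undoing the scaling, we obtain Theorem \ref{th-main}. \qed

\subsection{Proof of Theorem \ref{th-cons}}

(i) Take $u$ from Theorem \ref{th-main} with $\nu>\max\{a,2\}$. Approximate $u_0$ in $H^{1/2}$ by spherically symmetric $u_0^k \in C_c^\infty$. For large $k$, the conditions on charge and energy hold, and $T_k<\infty$ by \cite{FL}. By continuous dependence, $\liminf T_k \geq T$, and $u^k(t) \to u(t)$ for each $t<T$. So the lower limit of the suprema is at least $\min\{1,T-t\}^a\|u(t)\|_{H^{1/2}}$, for every $t<T$. This is unbounded by (\ref{eq-rate}).

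(ii) Take $u$ from Theorem \ref{th-main} with $\|u_*\|_2<\eps/2$. By (\ref{eq-profile}), the function $e^{-i\gamma(t)}\lambda(t)^{3/2}u(t,\lambda(t)\,\cdot)$ is within $\eps$ of $Q$ in $H^{1/2}$ when $t$ is close to $T$. For $m=0$, it is the initial datum of a rescaled copy of $u$. \qed

\begin{appendix}

\section{Positivity of the Coupling Constant}

\begin{lemma} \label{lem-sign}
The constant $g_0$ in (\ref{def-gamma}) is positive.
\end{lemma}

\begin{proof}
Let $I(r)=\int_0^r y^{-1}\sin\phi \dd y$. Then $g_0=\int_0^\infty(-q')\,(\frac\pi2+I) \dd r$. Since $q$ decreases, it suffices to show that $I>-\pi/2$ everywhere. We write $\Si(x)=\int_0^x\theta^{-1}\sin\theta \dd\theta$.

On $(0,\infty)$ the function $\phi$ is strictly concave, with $\phi(0)=0$, and it tends to $-\infty$. In particular, $y\phi' \leq \phi$. Kato's inequality gives
\[ \int\phi'R^2=\ip{R}{|D|R} \geq \frac2\pi\int\frac{R^2}{|y|} . \]
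So $y\phi' \geq 2/\pi$ at some point, and $\phi_{\max}:=\max_{y>0}\phi \geq 2/\pi$.

A Gaussian in (\ref{ineq-GN}) shows that $\Nc \leq 2\sqrt2$. Also $W \leq \Nc/y$, and $W \leq W(0) \leq \frac\pi2\Nc$ by Kato's inequality. Therefore
\[ \phi(y) \leq \int_0^y\big(2\sqrt2\,\min\{\pi/2,1/y'\}-1\big) \dd y' . \]
The right side is concave, with its maximum at $y=2\sqrt2$. For $y \geq 2/\pi$ it equals $2\sqrt2\,(1+\log(\pi y/2))-y$. This is less than $3.11$ at $y=1$ and less than $2.62$ at $y=7$. Hence $\{\phi>\pi\} \subset [1,7]$.

We now follow $I(r)$ as $r$ increases. On the initial interval, where $\phi$ rises to $\min\{\phi_{\max},\pi\}$, we have $\mathrm{d}y/y \geq \mathrm{d}\phi/\phi$. There $I$ increases, by at least $\Si(\min\{\phi_{\max},\pi\})$. On $\{\phi>\pi\}$ it loses at most $\log7$. On the final interval, where $\theta=-\phi$ is positive, we have $\mathrm{d}y/y=\mathrm{d}\theta/(y|\phi'|)$. By concavity, $y|\phi'|$ is increasing there and is at least $\phi_{\max}+\theta$. By the alternating series test, the loss on this interval never exceeds
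\[ \int_0^\pi\frac{\sin\theta}{\phi_{\max}+\theta} \dd\theta \leq \min\{\Si(\pi),2/\phi_{\max}\} . \]
Elsewhere $I$ does not decrease.

If $\phi_{\max} \leq \pi$, it follows that $I \geq \Si(2/\pi)-\Si(\pi)>0.6-1.86$. If $\phi_{\max}>\pi$, then $I \geq \Si(\pi)-\log7-2/\pi>1.85-1.95-0.64$. In both cases $I>-\pi/2$.
\end{proof}

\section{Flat Solutions in a Coulomb Field}

\begin{proof}[Proof of Lemma \ref{lem-flat}]
{\em Reduction to finitely many conditions.} Let $\Ff_k$ be the space of odd functions in $H^k$ whose derivatives of order less than $k$ vanish at $0$. Put $U_1=U-\Nc/|x|$. The $n$-th term of $Y$ vanishes for $|x| \geq 2t_n$. In that region the $n$-th term of $U_1$ is $(N_n+\mbox{negligible})/|x|$. For $|x| \leq 2t_n$ we use the derivative bounds of Lemma \ref{lem-ext} and trade powers of $1/t_n$ for powers of $1/|x|$. This gives
\begin{equation} \label{ineq-temp}
|\dt^i\partial_x^jY|+|\dt^i\partial_x^jU_1| \leq o(1)\,\big(1+|x|^{-(2\nu+2)(i+j+1)}\big) \quad \mbox{for $i \leq L$},
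\end{equation}
and $Y$ has bounded support.

By Hardy's inequality, multiplication by $1/|x|$ or by $\dt^iU_1$ maps $\Ff_{k'}$ to $\Ff_k$ if $k'$ is large enough in terms of $k$, $L$ and $\nu$. The formula $\Phi_0[\rho](x)=-2\int_0^{|x|}(1/y-1/|x|)\rho \dd y$ shows that $\Phi_0[\rho]$ vanishes at $0$ to the same order as $\rho$. So the same mapping property holds for all multilinear terms in $\Phi_0[|Y+w|^2-|Y|^2](Y+w)$ and in its time derivatives. We choose $k_0>k_1>\dots>k_L \geq k_*$ such that all these terms map $\Ff_{k_l}$ to $\Ff_{k_{l+1}}$, and $\Ff_{k_L}$ to $H^1$. We then take the order $K$ of negligible errors so large that $\mathsf{r}=o(1)$ in $C^L([0,T];H^{k_0})$.

By Taylor's theorem, (\ref{eq-w}) holds if the Taylor coefficients of order $l<L$ at $t=0$ of the expression in it vanish. This means that
\[
i(l+1)w_{l+1}=D_mw_l-\mathsf{r}_l+(\mbox{terms in $\Ff_{k_{l+1}}$ determined by $w_0,\dots,w_l$}),
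\]
where $\mathsf{r}_l$ is the $l$-th Taylor coefficient of $\mathsf{r}$. Given $w_0 \in \Ff_{k_0}$, we define $w_{l+1}$ by this recursion, after applying a fixed bounded projection of $H^{k_{l+1}}_{\rm odd}$ onto $\Ff_{k_{l+1}}$ to the right side. The projections have no effect if the finite vector
\[
\Jj(w_0)=\big(\partial_x^j(D_mw_l-\mathsf{r}_l)(0)\big)_{l<L,\ j<k_{l+1},\ j\ {\rm odd}}
\]
is zero.

The map $\Jj$ is a real polynomial. Let $\Jj_0$ be its linear part in the case $m=0$ and $Y=U_1=\mathsf{r}=0$. By (\ref{ineq-temp}), on the ball $\|w_0\| \leq C\delta$ the difference $\Jj-\Jj_0$ is $O(\delta^3+m)+o(1)$, and its Lipschitz constant is $O(\delta^2+m)+o(1)$. We claim that $\Jj_0$ is surjective, and that its kernel contains a function $w_*$ as in the lemma. Given this, we look for $w_0$ in $\delta w_*$ plus the range of a right inverse of $\Jj_0$. The contraction principle gives a zero of $\Jj$ within $O(\delta^3)$ of $\delta w_*$, and it is continuous in the parameters.

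{\em Surjectivity.} Let $\tilde g(z)=\int_0^\infty g\,x^{z-1} \dd x$ be the Mellin transform. For odd $g \in H^k$ it is meromorphic on $\frac12-k<\re z<\frac12$. Its only possible poles are simple and lie at $z=-j$, $j$ odd, with residues $g^{(j)}(0)/j!$. Harmonic extension to the upper half-plane shows that $|D|(\operatorname{sgn}x\,|x|^z)=z\cot(\pi z/2)\operatorname{sgn}x\,|x|^{z-1}$. For $g \in \Ff_k$ with $k \geq 2$, we therefore have
\begin{equation} \label{eq-mellin}
\widetilde{Hg}(z+1)=h(z)\,\tilde g(z), \qquad h(z)=z\cot(\pi z/2)-\Nc,
\end{equation}
first for $-1<\re z<-\frac12$ and then by continuation. The function $h$ has simple poles at the negative even integers. At the negative odd integers it equals $-\Nc \neq 0$.

Let $w_0 \in C_c^\infty(\RR\setminus\{0\})$ be odd, so that $\tilde w_0$ is entire. Suppose that the components of $\Jj_0w_0$ with first index less than $l$ vanish. Then $w_l=(-i)^lH^lw_0/l!$. By (\ref{eq-mellin}), the component $(l,j)$ is a nonzero multiple of the residue of
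\[ h(z)\,h(z+1)\cdots h(z+l)\,\tilde w_0(z) \quad \mbox{at $z=-j-l-1$} . \]

Fix $(l,j)$ and put $z_0=-j-l-1$. We can prescribe finitely many Taylor coefficients of $\tilde w_0$ at finitely many points, because the functions $x^z\log^ix$ are linearly independent. We let $\tilde w_0$ vanish to order $L$ at all integers in $[-k_0,-1]$ other than $z_0$. At $z_0$ we let it vanish to an order exactly equal to the number of even integers among $z_0,\dots,z_0+l-1$. By induction, all components with first index less than $l$ vanish, and so do the components $(l,j')$ with $j' \neq j$. The component $(l,j)$ does not vanish, since $z_0+l$ is even and $h$ has no zero at a negative integer. Thus $\Jj_0$ is triangular on these functions, with nonzero diagonal, and it is surjective.

{\em Negative energy.} Let $P(z)=\prod_{i=1}^{k_0}(1+z/i)^L$. For $0 \neq g_1 \in C_c^\infty(\RR)$ and large $a$, put
\[ w_*=P(-x\partial_x)\big(\operatorname{sgn}x\;g_1(a^{-1}\log|x|)\big) . \]
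Then $\tilde w_*$ contains the factor $P(z)$, so $\Jj_0w_*=0$. By (\ref{eq-mellin}) and Plancherel's theorem,
\[
\ip{w_*}{Hw_*}=\frac1\pi\int_\RR\big(\tau\coth(\pi\tau/2)-\Nc\big)\,|\tilde w_*(i\tau)|^2 \dd\tau .
\]
As $a \to \infty$, the measure $|\tilde w_*(i\tau)|^2 \dd\tau$ concentrates at $\tau=0$. There the first factor equals $2/\pi-\Nc$. This is negative, because $2\Nc=\int WR^2 \leq \frac\pi2\Nc^2$.
\end{proof}

\end{appendix}

\frenchspacing
\end{document}
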